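\documentclass{elsart}

\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\dv}{{\rm div}\,}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}

\begin{document}

\begin{frontmatter}

\title{Stable blow up of radial solutions without vacuum to the
compressible Navier-Stokes equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier-Stokes equations of a polytropic gas with
constant viscosities and no heat conduction. For every specific heat
ratio $\gamma>1$ and every sufficiently large space dimension, we
prove that a radial solution blows up in finite time if its inward
momentum is large enough and the gas near the origin is initially calm.
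The criterion holds on an open set of smooth radial data with density
and temperature bounded away from zero. This set is dense in $H^l$ for
$l<n/2-1$, and for its elements the pressure, temperature and entropy
become unbounded. The proof uses no self-similar profile.
\end{abstract}

\end{frontmatter}

\section{System, earlier results and the problem}

Let $\rho$, $u$ and $p$ be the density, velocity and pressure of a
viscous polytropic gas in $\R^n$, $n\ge3$, which does not conduct heat.
They satisfy the system (NS):
$$\partial_t\rho+\dv(\rho u)=0,\eqno(1.1)$$
$$\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=\dv{\mathbb T},\eqno(1.2)$$
$$\partial_tp+u\cdot\nabla p+\gamma p\,\dv u=(\gamma-1)\Phi,\eqno(1.3)$$
where
$${\mathbb T}_{ij}=\mu(\partial_iu_j+\partial_ju_i)+\lambda\,\dv u\,\delta_{ij},
\qquad \Phi=\sum_{i,j}{\mathbb T}_{ij}\partial_ju_i .$$
The constants obey $\gamma>1$, $\mu>0$, $\lambda+\frac2n\mu>0$, so that
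$\Phi\ge(\lambda+\frac2n\mu)(\dv u)^2$. We put $\nu=2\mu+\lambda$. Up to
constants, the temperature is $\theta=p/\rho$ and the entropy is
$S=\log K$, where $K=p\rho^{-\gamma}$. The initial data are denoted by
$(\rho_0,u_0,p_0)$.

Away from vacuum the Cauchy problem is locally well posed in Sobolev
spaces \cite{VK}. In one dimension the solutions are global \cite{Li}.
The first negative results came from integral functionals of the type
used by Sideris for inviscid gases \cite{Sid}. Xin \cite{Xin} and Xin
and Yan \cite{XY} excluded global smooth solutions when a mass of gas is
surrounded by vacuum. Rozanova \cite{Roz} asked what happens when the
gas fills the whole space. For $n\ge3$ she excluded global solutions
with nonzero momentum, under hypotheses on the spatial decay and on the
entropy which must hold at all times.

Singularities without vacuum were first constructed by Merle,
Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for the isentropic system;
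see also \cite{BCG,CGSS,SWWZ}. Gu and Huang \cite{GH} recently extended
the construction to the heat-conducting system. In these works $n=3$ and
$\gamma<1+2/\sqrt3$. The solution follows a smooth self-similar
implosion of the Euler equations, and the data are found by tuning
finitely many unstable parameters. Computations indicate that such
implosions are unstable even among radial flows \cite{Bia}.

Stability results are available for the Euler equations. The implosion
of Chen, Shkoller and Vicol \cite{CSV} is radially stable provided the
pressure vanishes at the origin. The radial stability of Guderley's
converging shock \cite{Gud,JLS} is treated by Cialdea \cite{Cia}.
Whether unbounded focusing is stopped by dissipation or by instability
is an old question, discussed by Zababakhin \cite{Zab}.

This leaves the following problem. Is blow up of a viscous gas without
vacuum exceptional, or can it persist under all small perturbations of
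the data, at least the radial ones? Can it be read off from an explicit
inequality for the data?

We show that for every $\gamma>1$ and all large $n$ there is such an
inequality, and that it defines an open set of radial data. To our
knowledge, no open set of blowing up radial data with positive density
was known for the compressible Navier-Stokes equations with constant
viscosities, in any dimension. The case $n=3$ is not covered; see
Section 3.1.

\section{Inward momentum, class of solutions and the main theorems}

A flow is called radial if $\rho$ and $p$ depend only on $t$ and
$r=|x|$, and $u=U(t,r)x/r$. We write $B_R=\{|x|<R\}$. For $R>0$ we
introduce the inward momentum
$$M=-\int\limits_0^{3R}\chi(r/R)\,\rho_0U_0\,dr,\qquad
\chi(r)=\min\{1,3-r\}.$$

\begin{defn}
A solution of (NS) belongs to the class ${\mathfrak R}(\cE)$ on a time
interval if it is radial and $C^\infty$ there, $\rho>0$, $p>0$, and
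$\frac12\int\rho|u|^2dx\le\cE$ at all times of the interval.
\end{defn}

Fix $\bar\rho,\bar p>0$. Let $\mathfrak X$ be the set of radial data
with $\rho_0,p_0>0$ such that $(\rho_0-\bar\rho,u_0,p_0-\bar p)$ lies in
$H^m(\R^n)$ for all $m$. Such data generate a unique solution with
values in $\mathfrak X$ on a maximal interval $[0,T_*)$.

\begin{remark}
If the total energy is finite and conserved, as in \cite{Roz}, it can
be taken as $\cE$. For data in $\mathfrak X$ we take
$$\cE=\int\limits_{\R^n}\Big(\frac12\rho_0|u_0|^2+I(p_0)\Big)dx,\quad
I(p)=\frac{p-\bar p-\gamma\bar p\,\big((p/\bar p)^{1/\gamma}-1\big)}{\gamma-1}\ge0.
\eqno(2.1)$$
Indeed, by (1.2) and (1.3) the time derivative of this functional along
the solution equals $-\int(\bar p/p)^{1-1/\gamma}\Phi\,dx\le0$.
\end{remark}

\begin{theorem}
For every $\gamma>1$ there is $n_0=n_0(\gamma)$, and for every
$n\ge n_0$ there is $C_*=C_*(n,\gamma)$, with the following property.
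Suppose that for some $R>0$, $\rho_*>0$, $p_*\ge0$ the data satisfy
$$M\ge C_*\,\nu\log\Big(e+\frac{\rho_*\cE}{\nu^2R^{n-2}}\Big),\qquad
M\ge C_*R\sqrt{\rho_*p_*},\eqno(2.2)$$
$$|\log(\rho_0/\rho_*)|\le1\quad\mbox{in }B_{4R},\eqno(2.3)$$
$$|p_0-p_*|+\nu|\dv u_0|\le\frac{\nu^2}{\rho_*R^2}
\exp\Big(-\frac{C_*\rho_*p_*R^2}{\nu M}\Big)\quad\mbox{in }B_R.\eqno(2.4)$$
Then (NS) has no solution of the class ${\mathfrak R}(\cE)$ with these
data on $[0,C_*\rho_*R^2/M]$.
\end{theorem}

\begin{remark}
The inequalities (2.2) say that a Reynolds number and a Mach number are
large. For example, let $\rho_0=\bar\rho$, $p_0=\bar p$, and let
$u_0\in C_0^\infty$ vanish in $B_R$, with
$M\ge C_*R\sqrt{\bar\rho\bar p}$. These fixed data blow up for all
small $\nu$, before a time which does not depend on $\nu$.
\end{remark}

The next theorem shows that the thermodynamic variables themselves blow
up.

\begin{theorem}
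Let $n\ge n_0$, and let data from $\mathfrak X$ satisfy (2.2)--(2.4),
with $\cE$ given by (2.1). Then $T_*\le C_*\rho_*R^2/M$, and none of
$p$, $\theta$, $S$ is bounded above on $[0,T_*)\times\R^n$.
\end{theorem}

\begin{theorem}
Let $n\ge n_0$ and $t_*>0$. There is a subset of $\mathfrak X$, open in
the topology of $H^m$ for all $m>\frac n2+1$ and dense in the topology
of $H^l$ for all $l<\frac n2-1$, whose elements satisfy the hypotheses
of Theorem 2.2 and have $T_*<t_*$.
\end{theorem}

\section{Proof of the theorems}

We divide the gas into layers whose masses decrease by the factor $e$,
and follow the front of the disturbance through them. A front which
crosses a layer much faster than diffusion must heat a fixed fraction
of it (Lemma 3.4). The heated gas then forces the front to cross one of
the next $J$ layers in a quarter of the time (Lemma 3.5). The number $J$
does not depend on $n$, while $J$ layers change the radius only by the
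factor $e^{-J/n}$. For large $n$ the Reynolds number of the front
therefore doubles, and the argument can be repeated.

By scaling we assume $\nu=\rho_*=R=1$. Then $2\mu<3/2$. The letters
$c,C$ denote positive constants which depend {\it only on} $\gamma$,
and $C(n)$ may also depend on $n$. We fix $T\in(0,1]$, to be chosen
later, and a solution of the class ${\mathfrak R}(\cE)$ on $[0,T')$,
$T'\le T$, which satisfies (2.3). Put
$$\Lambda=\log(e+\cE)+p_*T.$$
By the energy bound, some particle starting in $B_4\setminus B_3$ has
$\int U^2dt\le C(n)\cE$. Trajectories do not cross, so all particles
starting in $B_3$ satisfy
$$r\le4+C(n)\sqrt{\cE}.\eqno(3.1)$$

\medskip
{\it The equations along trajectories.} The mass
$m=\int_0^r\rho\,r^{n-1}dr$ is constant along trajectories. From now on
the subscript $t$ denotes the derivative at fixed $m$. Let
$$d=\dv u,\qquad \sigma=p-d,\qquad b=(n-1)U/r,$$
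$$\cL\varphi=\dv(\rho^{-1}\nabla\varphi)=\rho\,(r^{2n-2}\varphi_m)_m .$$
Thus $-\sigma$ is the effective viscous flux \cite{Hoff}, and $b$ is
$\frac{n-1}n$ times the mean value of $d$ over $B_r$. For radial fields
$\dv{\mathbb T}=\nabla d$, $|\nabla u|^2=d^2+q$ and $\Phi=d^2+2\mu q$,
where $q=\frac n{n-1}b^2-2bd$. Hence
$$(\log\rho)_t=\sigma-p,\qquad U_t=-r^{n-1}\sigma_m,\eqno(3.2)$$
$$K_t=(\gamma-1)\rho^{-\gamma}\Phi\ge0,\qquad d^2\le2\Phi+9b^2.\eqno(3.3)$$
Taking the divergence of the acceleration gives
$d_t=-\cL\sigma-|\nabla u|^2$. Together with (1.3) this yields
$$\sigma_t-\cL\sigma=-\gamma\sigma d+(1+2\mu(\gamma-1))\,q .$$
The one-dimensional form of this equation is used in \cite{Li,LX}. It
follows that
$$|\sigma_t-\cL\sigma|+|p_t|\le C(|\sigma|+p+|b|)(|d|+|b|).\eqno(3.4)$$

\medskip
{\it Layers and the front.} Let $m_0$ be the initial value of $m$ at
$r=1$. We label particles by $\xi=\log(m_0/m)$, so that the origin is
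$\xi=\infty$. The $j$-th layer is $j\le\xi\le j+1$. Its width is of
the order of
$$\ell_j=\frac1n\,(nm_0e^{-j})^{1/n}<1,\qquad j=0,1,\dots$$
We define
$$N=\max\{|\sigma-p_*|,|p-p_*|\},\qquad
N^*(\xi,t)=\sup_{\xi'\ge\xi}N(\xi',t),$$
$$W(\xi,t)=\int\limits_\xi^\infty\rho^{-1}e^{\xi-\xi'}d\xi'=\frac{r^n}{nm}.$$
Since $|d|\le2N$ and $|b|\le2N^*$, there is $C_0=C_0(\gamma)\ge1$ with
$$|\sigma_t-\cL\sigma|+|p_t|\le C_0(N^*+p_*)N^*.\eqno(3.5)$$
Put $\vartheta(t)=e^{-C_0p_*(T-t)}\le1$. We assume that
$$N^*(0,0)\le\vartheta(0);\eqno(3.6)$$
this follows from (2.4) if $C_0T\le C_*/M$. Let $T_0=0$. For $j\ge1$
let $T_j$ be the first time in $[0,T')$ at which
$N^*(j,t)=\vartheta(t)\ell_j^{-2}$, and $T_j=\infty$ if there is none.
The finite $T_j$ increase strictly. The crossing time and the Reynolds
number of the $j$-th layer are
$$\Delta_j=T_{j+1}-T_j,\qquad \cR_j=\ell_j^2/\Delta_j .$$
By (3.2) and $\ell_{i+1}^{-2}\le2\ell_i^{-2}$,
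$$|\log\rho(\xi,T_j)|\le1+4\sum_{i<j}\cR_i^{-1}\qquad\mbox{for }\xi\ge j.\eqno(3.7)$$

To pass to the {\it units of the layer} $j$ means to divide $x$ by
$\ell_j$, to replace $t$ by $(t-T_j)/\ell_j^2$ and $\xi$ by $\xi-j$, and
to multiply $u$ by $\ell_j$ and $p,p_*$ by $\ell_j^2$. The equations,
the function $W$ and the relation $\vartheta'=C_0p_*\vartheta$ are
unchanged. In these units $m=n^{n-1}e^{-\xi}$, and the crossing time is
$\varepsilon=1/\cR_j$. We also use the label
$$z=\frac n2\,(1-e^{-2\xi/n}).$$
It is a smooth function of $(t,x)$ up to the origin, because $m^{2/n}$
is. We have $e^{-\xi}d\xi\le dz\le d\xi$ for $\xi\ge0$, and $z\ge2/3$
for $\xi\ge1$. A direct computation gives
$\cL=a_2\partial_z^2+a_1\partial_z$, where
$$a_2=\Big(1-\frac{2z}n\Big)\rho W^{2-\frac2n},\qquad
a_1=\Big(1-\frac2n\Big)\rho W^{2-\frac2n}-\Big(2-\frac2n\Big)W^{1-\frac2n}.$$
So if $|\log\rho|\le4$ in a ball $\{z\ge z_0\}$, $z_0\ge0$, then in this
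ball
$$|a_1|+|a_2|\le C,\qquad\mbox{and}\qquad a_2\ge c\ \mbox{ where }z\le2/3.\eqno(3.8)$$

We shall use the local maximum principle of Krylov and Safonov.

\begin{lemma}
Let $0<h\le1$, and let a smooth function $w$ satisfy
$w_\tau-a_2w_{yy}-a_1w_y\le\psi$ in
$\Omega=[y_0-h,y_0+h]\times[(\tau_0-h^2)_+,\tau_0]$, where
$k^{-1}\le a_2\le k$ and $|a_1|\le k$. If $\tau_0<h^2$, assume that
$w<0$ at $\tau=0$. Then, with a constant $C_k$ depending only on $k$,
$$w_+^2(y_0,\tau_0)\le C_k\iint\limits_\Omega(h^{-3}w_+^2+h\psi^2)\,dy\,d\tau.$$
\end{lemma}

\begin{pf}
For $\tau_0\ge h^2$ see \cite[Chapter VII]{Lie}. Otherwise let $\zeta$
be smooth and convex, with $\zeta=0$ on $(-\infty,0]$ and $\zeta'\le1$.
The function $\zeta(w)$, extended by zero to $\tau<0$, satisfies the
same inequality with $\psi_+$. Apply the first case, and let
$\zeta(w)\to w_+$.
\end{pf}

In the next two lemmas we work in the units of a layer with
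$T_{j+1}<\infty$. Let $C_1=8C_0+8$, assume $C_1\varepsilon\le1$, and put
$Q(t)=\vartheta\,(1+C_1t)\le2$. We fix a parameter $s\ge1$ and an
interval $[t_0,t_1]\subset[0,\varepsilon]$ of length at most $s^{-2}$.

\begin{lemma}
There is $A=A(\gamma)$ with the following property. Let $p_*\le s^2$,
$0\le E_0\le e^{-A}s^2$, $z_1\ge0$, and
$$B=Q+E,\qquad E=E_0\exp\big(As^2(t-t_0)-s(z-z_1)\big).$$
Suppose that in the region $z\ge z_1$, $t_0\le t\le t_1$ we have
$|\log\rho|\le4$, that $N\le B$ at $t=t_0$, and that
$|\sigma-p_*|\le B$ at $z=z_1$. Then $N\le B$ in the whole region.
\end{lemma}

\begin{pf}
We have $B_t=C_0p_*Q+C_1\vartheta+As^2E$, and $|\cL B|\le Cs^2E$ by
(3.8). Since $Q\le2\vartheta$ and $E\le s^2$,
$$C_0(B+p_*)B\le C_0p_*Q+8C_0\vartheta+3C_0s^2E.$$
For large $A$ we obtain $B_t>|\cL B|+C_0(B+p_*)B$. This strict
inequality persists if a small positive constant is added to $B$.
Consider the first time at which $N$ touches the increased barrier. As
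$B$ decreases in $z$, we have $N^*\le B$ at that time. A contact of
$\pm(p-p_*)$ gives $|p_t|\ge B_t$. A contact of $\pm(\sigma-p_*)$ occurs
inside the ball and gives $|\sigma_t-\cL\sigma|\ge B_t-\cL B$. Both
contradict (3.5).
\end{pf}

Let $\delta>0$. We call a particle {\it hot} if at some time in
$[0,\varepsilon]$ it has $|\log\rho|\le4$ and $K>\delta^4s^2$. Let $\cH$
be the set of labels $z$ of hot particles. Let $\cP(t,X)$ be the
statement that at time $t$, for all $z\ge X$,
$$N\le Q(t)+\delta^2s^2e^{-s(z-X)},\qquad
|\log\rho|\le2+4t+e^{-s(z-X)}.$$
It remains true if $X$ is increased. The next lemma says that the front
has speed $O(s)$ where hot particles are scarce.

\begin{lemma}
There are $\delta,A_1,s_0>0$, depending only on $\gamma$, with the
following property. Let $s\ge s_0$, $p_*\le\delta^2s^2$,
$0\le z_0\le1/2$, and
$$|\cH\cap[z_0,z_0+h]|\le\delta^2h\qquad\mbox{for }0<h\le2/s.\eqno(3.9)$$
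Then $\cP(t_0,z_0)$ implies $\cP(t_1,z_0+A_1/s)$.
\end{lemma}

\begin{pf}
We choose $\delta$ small and then $s_0$ large. Put $y=s(z-z_0)$ and
$\tau=s^2(t-t_0)\le1$. Divide $\sigma,p,p_*,d,b,K,N,Q$ by $s^2$ and
$\Phi$ by $s^4$. Then (3.3) and (3.4) keep their form, with
$\cL=a_2\partial_y^2+s^{-1}a_1\partial_y$, and
$Q\le2s^{-2}\le\delta^2$. At $\tau=0$ we have $|\sigma|,p\le3\delta^2$
and $|\log\rho|\le7/2$ for $y\ge0$.

Let $\sigma_h(\tau)=\max_{h\le y\le2h}|\sigma|$, and let $\|\cdot\|$ be
the norm of $L^2(0,\tau')$. Suppose that on $[0,\tau']$
$$\begin{array}{c}
|\log\rho|\le4\ \ (y\ge0),\qquad p\le\delta\ \ (0\le y\le1),\\[3pt]
h\sigma_h\le\delta,\qquad\|\sigma_h\|\le\delta\qquad(0<h\le1/2).
\end{array}\eqno(3.10)$$
We shall improve each of these bounds. By continuity in $\tau'$ they
then hold on the whole interval.

Since $|\sigma-p_*|\le3\delta$ at $y=1$, Lemma 3.2 and then (3.2) give
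$$N\le Q+3\delta e^{A+1-y},\qquad|\log\rho|\le2+4t+e^{1-y}
\qquad(y\ge1),\eqno(3.11)$$
provided $12\delta e^A\le1$. For $y\le1$ the change of $\log\rho$ is at
most $2\delta$. This improves the density bound.

Let $\bar b=\max_{0\le y\le2}|b|$. Since $b$ is a mean value of $d$,
(3.11) gives
$$\bar b\le C\int\limits_{y\ge0}|d|\,e^{-\xi}d\xi\le
\frac Cs\Big(1+\int\limits_0^1(|\sigma|+p)\,dy\Big).$$
Hence $\|\bar b\|\le C/s\le\delta^2$. Integrating (3.4) in time, we
obtain the improved bound $p\le C\delta^2$ for $y\le1$.

A particle $y\in[0,2]$ which is not hot has $K\le\delta^4$ on
$[0,\tau']$. By (3.3) it has $p\le C\delta^4$ and
$\int\Phi\,d\tau\le C\delta^4$, and therefore
$$\|\sigma(y,\cdot)\|^2\le C\delta^4.\eqno(3.12)$$
Fix $h\le1/2$ and put
$$Y(\tau)=\max_{h/2\le y\le3h}(|\sigma|+p+|b|),\qquad
\Gamma(\tau)=\frac1h\int\limits_{h/2}^{3h}\sigma^2dy+h^4Y^4.$$
By (3.10), (3.11) and $|b(y)|\le\sup_{y'\ge y}|d(y')|$, we have
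$Y\le C\delta/h$. Also $\|Y\|\le C\delta$. We use (3.12) outside $\cH$
and (3.9) on $\cH$ to get
$$\int\limits_0^{\tau'}\Gamma\,d\tau\le C\delta^4+C\delta^2\|Y\|^2\le C\delta^4 .$$
Now apply Lemma 3.1, with radius $h/2$, to $w=\pm\sigma-4\delta^2$. By
(3.4) we may take $\psi=CY^2$. This gives
$$\sigma_h^2(\tau)\le C\delta^4+\frac C{h^2}
\int\limits_{(\tau-h^2)_+}^{\tau}\Gamma .$$
Hence $h\sigma_h\le C\delta^2$ and $\|\sigma_h\|\le C\delta^2$, which
improves the remaining bounds. Finally, (3.11) is the assertion of the
lemma with $A_1=A+1+\log(3/\delta)$.
\end{pf}

We return to the original units.

\begin{lemma}
There is $C_2=C_2(n,\gamma)$ with the following property. Let
$T_{j+1}<\infty$, $\cR_j\ge C_2(1+p_*T)$, and $|\log\rho(\xi,T_j)|\le2$
for $\xi\ge j$. Then there is a set of labels $\xi\in[j,j+1]$, of measure
at least $c_0=c_0(\gamma)>0$, each of which has
$$|\log\rho|\le4,\qquad K\ge c\,\ell_j^2/\Delta_j^2$$
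at some time in $[T_j,T_{j+1}]$.
\end{lemma}

\begin{pf}
Take $s=\cR_j/(16A_1)$. We have
$\ell_j^2p_*\le\cR_jp_*T\le\cR_j^2/C_2$ and
$\vartheta\ge e^{-C_0\cR_j/C_2}$. So for large $C_2$, in the units of the
layer $j$,
$$s\ge s_0,\quad s^2\varepsilon\ge1,\quad p_*\le\delta^2s^2,\quad
C_1\varepsilon\le\frac1n,\quad s^2e^{-s/3}\le\frac\vartheta n .$$
It suffices to show that $\cH'=\cH\cap[0,2/3]$ has measure greater than
$\delta^2/16$. Suppose not. By the one-sided maximal inequality of
F.~Riesz, the open set $\mathcal B$ of those $z$ for which
$|\cH'\cap[z,z+h]|>\delta^2h$ for some $h>0$ has measure at most $1/16$.

Divide $[0,\varepsilon]$ into at most $2s^2\varepsilon$ intervals of
length at most $s^{-2}$. We start from $\cP(0,0)$, which holds by the
hypotheses. On each interval we first increase $X$ to the nearest point
outside $\mathcal B$, and then apply Lemma 3.3. The moves of the first
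kind cover disjoint parts of $\mathcal B$. Those of the second kind add
up to at most $2s\varepsilon A_1=1/8$. Thus $X<1/4$ throughout, and
$\cP(\varepsilon,1/4)$ holds. For $z\ge2/3$ it gives
$$N(z,\varepsilon)\le\vartheta\,(1+2/n)<\vartheta\,e^{2/n}.$$
This contradicts the definition of $T_{j+1}$.
\end{pf}

The following lemma is the main step. It assumes nothing about the flow
behind the front except the bound (3.1).

\begin{lemma}
There is an integer $J=J(\gamma)$, and for $n\ge J$ there is
$C_3=C_3(n,\gamma)\ge C_2$, with the following property. Let
$T_{j+1}<\infty$ and
$$\sum_{i<j}\cR_i^{-1}\le\frac18,\qquad\cR_j\ge C_3(j+\Lambda).$$
Suppose that either $T_j+J\Delta_j<T'$ or all $T_i$ are finite. Then
there is $j'\in(j,j+J]$ such that
$$\Delta_{j'}\le\Delta_j/4,\qquad T_{j'+1}\le T_j+J\Delta_j.$$
\end{lemma}

\begin{pf}
Let $J=4\tau_*+1$, where the integer $\tau_*=\tau_*(\gamma)$ is chosen at
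the end. The constants $c,C$ below do not depend on $\tau_*$. We use the
units of the layer $j$ and the time $\tau=t/\varepsilon$. Put
$\tau_i=(T_{j+i}-T_j)/\Delta_j$, so that $\tau_0=0$ and $\tau_1=1$. By
$\omega$ we denote an error which can be made smaller than any given
constant by increasing $C_3$.

Suppose some $i\ge1$ has $\tau_{i+1}\le\tau_*$ and
$\tau_{i+1}-\tau_i\le1/4$. The least such $i$ is at most $4\tau_*$, and
$j'=j+i$ is as required. So we assume that there is no such $i$, and
derive a contradiction. Under this assumption
$$\tau_i\le\tau\le\tau_*\quad\mbox{implies}\quad i\le4\tau.\eqno(3.13)$$
In particular $\tau_J>\tau_*$, and in both cases of the lemma the
solution exists for $0\le\tau\le\tau_*$. By (3.7), (3.2) and $n\ge J$,
$$N\le e^2,\quad|\log\rho|\le2\qquad\mbox{for }\xi\ge i,\ \
\tau\le\min\{\tau_i,\tau_*\},\ \ 0\le i\le J.\eqno(3.14)$$
By (3.13), these bounds hold up to time $\tau$ for all $\xi\ge4\tau+1$.

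Put $\pi=\varepsilon^2p$. If $\tau_{i+1}\le\tau\le\tau_*$, then
$\cR_{j+i}\ge e^{-2}\cR_j/\tau_*$, so Lemma 3.4 applies to the layer
$j+i$. As $K$ does not decrease, $\pi\ge c\tau^{-2}\rho^\gamma$ on a
subset of $[i,i+1]$ of measure $c_0$. Since
$\int_i^{i+1}\rho^{-1}d\xi\le eW(i,\tau)$, Jensen's inequality gives
$$\int\limits_i^{i+1}\pi\,d\xi\ge c\,\tau^{-2}\,W(i,\tau)^{-\gamma}
\qquad(\tau_{i+1}\le\tau\le\tau_*).\eqno(3.15)$$

{\it Step 1. A moment with the Newtonian weight.} Let $\alpha=1-2/n$ and
$$f=e^{-\xi}(r/n)^{2-n}=e^{-2\xi/n}W^{-\alpha}.$$
Then $f_\tau=-\varepsilon\frac{n-2}{n-1}\,bf$, and (3.2) gives
$$f_{\tau\tau}=\frac{n-1}{n-2}\,\frac{f_\tau^2}f-\alpha\varepsilon^2\sigma_\xi,
\qquad\varepsilon^2\sigma=\pi+\varepsilon(\log\rho)_\tau .$$
Where (3.14) holds and $\xi\le J$, we have $e^{-4}\le f\le e^2$ and
$|f_\tau|\le C\varepsilon$. This applies in particular at $\tau=0$. With
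$g(\xi)=\xi/(1+\xi)$ we define
$$F(\tau)=\int\limits_0^Jg\,\big(f(\xi,\tau)-f(\xi,0)\big)d\xi,\qquad
P(\tau)=\int\limits_0^\tau\!\int\limits_0^J
\Big(g\,\frac{f_\tau^2}f+\frac13\,g'\pi\Big)d\xi\,d\tau .$$
Integration by parts yields
$$F''\ge P'+\alpha\varepsilon\frac d{d\tau}\int\limits_0^Jg'\log\rho\,d\xi
-\varepsilon^2|\sigma(J,\tau)|.$$
By (3.14), $|F'(0)|\le CJ\varepsilon$ and
$\varepsilon^2|\sigma(J,\tau)|\le e^2\varepsilon^2+\varepsilon\Lambda$.
By Jensen's inequality and (3.1),
$$\int\limits_0^Jg'\log\rho\,d\xi\ge-J\log\big(1+e^JW(0,\tau)\big)
\ge-C(n)(j+\Lambda).$$
Since $\varepsilon(j+\Lambda)\le1/C_3$, we conclude that
$$F'\ge P-\omega\qquad\mbox{on }[0,\tau_*].\eqno(3.16)$$
Moreover, the labels $\xi\ge4\tau+1$ contribute at most $\omega$, in
absolute value, to $F(\tau)$ and to $F'(\tau)$.

{\it Step 2. The first layer supplies momentum.} We claim that
$P(2)\ge c_1$ for some $c_1=c_1(\gamma)>0$. Let $\xi_0=c_0/2$ and
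$W_0=64e^{13}$. Suppose that $W(\xi_0,\tau)\le W_0$ for all
$\tau\in[1,2]$. The heated part of $[\xi_0,1]$ has measure at least
$c_0/2$, so the proof of (3.15) gives $P'\ge c$ on $[1,2]$. In the
opposite case there is $\tau\le2$ at which $W\ge W_0/e$, and hence
$f\le e^{-4}/4$, for all $\xi\in[0,\xi_0]$. For these labels $\sqrt f$
has changed by at least $e^{-2}/2$, so
$\int_0^2f_\tau^2f^{-1}d\tau\ge e^{-4}/2$. The claim follows in both
cases. By (3.16),
$$F'\ge P/2\ge c_1/2\qquad\mbox{on }[2,\tau_*].\eqno(3.17)$$

{\it Step 3. An upper bound.} Let $\beta=\frac{\gamma+4}{\gamma-1}$. We
claim that
$$F(\tau)\le C\tau^\beta\qquad\mbox{on }[2,\tau_*-1].\eqno(3.18)$$
Suppose first that $F(\tau)\ge600\tau$ for some $\tau\in[2,\tau_*]$.
Then $f(\xi_1,\tau)\ge F/(10\tau)$ for some $\xi_1\le4\tau+1$, and so
$W(\xi_1,\tau)\le10\tau/F$. Let $i=\lceil\xi_1\rceil$. Since $e^{-\xi}W$
decreases in $\xi$,
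$$W(i,\tau),\ W(i+1,\tau)\le10e^2\tau/F<e^{-2}.$$
By (3.14) this is possible only if $\tau_{i+1}<\tau$. Then
$i+1\le4\tau$ by (3.13), so $g'\ge c\tau^{-2}$ on $[i,i+1]$. Now (3.15)
shows that
$$P'\ge c\,\tau^{-\gamma-4}F^\gamma\qquad\mbox{whenever }F\ge600\tau.\eqno(3.19)$$
Suppose that $F(\bar\tau)\ge D\bar\tau^\beta$ for some
$\bar\tau\in[2,\tau_*-1]$ and $D\ge900$. As $F$ increases, (3.19) applies
on $[\bar\tau,\bar\tau+1]$. On this interval, by (3.17), the inequality
$F(\tau)\ge Y$ implies
$F(\tau+h)\ge Y+c\bar\tau^{-\gamma-4}Y^\gamma h^2$. So $F$ passes from
$Y$ to $2Y$ within the time
$C\bar\tau^{(\gamma+4)/2}Y^{-(\gamma-1)/2}$. The sum of these times over
$Y=2^kD\bar\tau^\beta$, $k\ge0$, is at most $CD^{-(\gamma-1)/2}$. If $D$
is large, the sum is less than $1$, and $F$ is unbounded on
$[\bar\tau,\bar\tau+1]$. This is impossible, and (3.18) follows.

{\it Step 4. A lower bound.} Let $2\le\tau\le\tau_*-1$ and
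$Z=F+40\tau$. Then $Z\ge\tau$ and $\int_0^{4\tau+1}gf\,d\xi\le Z$. The
Cauchy-Schwarz inequality gives $F'-\omega\le\sqrt{P'Z}$. Let
$\kappa=1/(2\beta+2)$ and $\omega\le\kappa c_1/4$. By (3.16) and (3.17),
$F'-\omega\ge(1-\kappa/2)\max\{P,F'\}$. Therefore
$$\frac{P'}P\ge(1-\kappa)\frac{F'}Z.\eqno(3.20)$$
By (3.17) we have $F'\ge cZ'$, and by (3.18) we have $Z(2)\le C$. So
(3.20) gives $P\ge cZ^c\ge c\tau^c$. Consequently $F'\ge(1-\kappa)Z'$
after a time $\hat\tau$ which depends only on $\gamma$. Using (3.20)
again, with $Z(\hat\tau)\le C$, we get
$$Z'\ge P/2\ge cZ^{1-2\kappa}\qquad(\tau\ge\hat\tau).$$
Thus $Z\ge c(\tau-\hat\tau)^{\beta+1}$. This contradicts (3.18) if
$\tau_*$ is large enough in terms of $\gamma$.
\end{pf}

The inward momentum is needed only to start the process.

\begin{lemma}
There is $C_4=C_4(n,\gamma)$ such that $M\ge C_4\Lambda$ implies
$\min\{T_1,T'\}\le C_4/M$.
\end{lemma}

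\begin{pf}
Label the particles by their initial radius $a$, and let $a_*<1$
correspond to $\xi=1$. For $t<\min\{T_1,T'\}$ put
$$G(t)=\frac1{n-2}\int\limits_{a_*}^3\chi(a)\,r(a,t)^{2-n}\rho_0\,a^{n-1}da.$$
Here $t\le1$ and $N\le C(n)$ for $a\le a_*$. Hence $r(a_*,t)\ge1/C(n)$
and $0\le G\le C(n)$. By (3.6), $|U_0|\le2r/n$ in $B_1$, so
$G'(0)\ge M-1$. By (3.2),
$$G''\ge\int\limits_{a_*}^3\chi\sigma_a\,da\ge
-\sigma(a_*,t)+\frac d{dt}\int\limits_2^3\log\frac\rho{\rho_0}\,da .$$
By Jensen's inequality the last integral is at least
$-\log\int_2^3\rho_0\rho^{-1}da\ge-n\log r(3,t)$. With (3.1) we obtain
$G'\ge M-C(n)\Lambda\ge M/2$, and the lemma follows.
\end{pf}

{\it Proof of Theorem 2.1.} Let $n_0=3J$ and $T=2JC_4/M$. If $C_*$ is
large, then by (2.2) we have $T\le1$, $C_0T\le C_*/M$ and
$\Lambda\le2M/C_*$. In particular (3.6) holds. Suppose that a solution
of the class ${\mathfrak R}(\cE)$ exists on $[0,T]$, and take $T'=T$.
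Lemma 3.6 gives $T_1\le C_4/M$, so $\cR_0\ge M/C(n)$. For large $C_*$
it follows that
$$\cR_0\ge32J,\qquad\cR_0\ge JC_3\Lambda .$$
We construct indices $0=j_0<j_1<\dots$ by taking for $j_{k+1}$ the index
which Lemma 3.5 provides for $j=j_k$. Since $e^{2J/n}\le2$, each step
gives
$$\Delta_{j_{k+1}}\le\frac{\Delta_{j_k}}4,\qquad
\cR_{j_{k+1}}\ge2\cR_{j_k},\qquad
\sum_{j_k\le i<j_{k+1}}\cR_i^{-1}\le\frac{2J}{\cR_{j_k}} .$$
After $k$ steps we have $j_k\le kJ$ and
$$\cR_{j_k}\ge2^k\cR_0\ge C_3(j_k+\Lambda),\qquad
\sum_{i<j_k}\cR_i^{-1}\le\frac{4J}{\cR_0}\le\frac18,$$
$$T_{j_k}+J\Delta_{j_k}\le\frac43JT_1<T.$$
So Lemma 3.5 applies again, and the construction never stops. Therefore
$T_j<T$ for all $j$, and $N^*(j,T_j)\ge\vartheta(0)\ell_j^{-2}\to\infty$.
By (3.1) these values are taken in a compact subset of
$[0,T]\times\R^n$. This contradicts smoothness and proves the theorem.

\medskip
For Theorem 2.2 we must exclude a milder singularity away from the
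origin. In the next lemma the constants may depend on the solution.

\begin{lemma}
Let the data belong to $\mathfrak X$, and let $T'=T_*$. If one of
$p,\theta,K$ is bounded on $[0,T_*)\times\R^n$, then all $T_j$ are
finite.
\end{lemma}

\begin{pf}
Suppose that $T_j=\infty$. In the ball $\xi\ge j$ the functions
$\sigma$, $p$, $\log\rho$ are bounded, and the radius of this ball stays
above some $r_0>0$. Following \cite{KS}, we consider
$$\Psi=\int\limits_0^t\sigma\,dt=\log\frac\rho{\rho_0}+\int\limits_0^tp\,dt .$$
By (3.2), $(r^{1-n}U)_t+(n-1)r^{-n}U^2=-\sigma_m$. Integrating in $t$
and in $m$, we find
$$|\Psi|\le C+2\sup_t\int\limits_{r_0}^\infty\rho|U|\,dr\le
C+C\sup_t\Big(\int\limits_{r_0}^\infty\rho\,r^{1-n}dr\Big)^{1/2}.$$
Since $K$ is bounded below, $\rho\le Cp^{1/\gamma}\le C(1+I(p))$. By
Remark 2.1, $\Psi$ is bounded, and so $\rho\le C$. In each of the three
cases of the lemma it follows that $p\le C$. Then also $\rho\ge c$ and
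$K\le C$. By (3.3) and $\Phi\ge cd^2$, we have
$\int_0^{T_*}\sigma^2dt\le C$ along every trajectory.

Let $Y$ be the supremum of $|\sigma|$ up to a time $t<T_*$. If $Y$ is
large, then $|\sigma|\ge Y/2$ at some point with $\xi<j$. In terms of
the initial radius $a$, the operator $\cL$ is uniformly elliptic with
bounded coefficients outside a neighborhood of $a=0$. The right side of
(3.4) is at most $CY^2$. Lemma 3.1 with $h=\eta Y^{-1/2}$ gives
$$Y/2\le C+Ch^{-1}+Ch^2Y^2=C+C\eta^{-1}Y^{1/2}+C\eta^2Y.$$
Taking $\eta$ small we get $Y\le C$. Hence $d$, $b$ and $\nabla u$ are
bounded.

The higher norms are now estimated in the usual way. Let $v=(\rho,p)$,
$k\ge1$, and let $\|\cdot\|$ be the norm of $L^2(\R^n)$. The Moser
inequalities applied to (1.1) and (1.3) give
$$\frac d{dt}\|\nabla^kv\|^2\le
C\|\nabla^kv\|\big(\|\nabla^kv\|+\|\nabla^{k+1}u\|\big).$$
The acceleration equals $\rho^{-1}(\Delta u-\nabla p)$. Testing this
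equation with $(-\Delta)^ku$ and using the Gagliardo-Nirenberg
inequality, we obtain
$$\frac d{dt}\|\nabla^ku\|^2+c\|\nabla^{k+1}u\|^2\le
C\|\nabla^k(u,v)\|^2+C\sum_{i=1}^k\|\nabla^kv\|^{i/k}\|\nabla^{k+1}u\|^{2-i/k}.$$
The $L^2$ norm of $(\rho-\bar\rho,u,p-\bar p)$ is controlled by (2.1)
and (1.1). By the inequalities of Young and Gronwall, all Sobolev norms
stay bounded. As $\rho,p\ge c$, the solution extends beyond $T_*$, a
contradiction.
\end{pf}

{\it Proof of Theorem 2.2.} The proof of Theorem 2.1 shows that
$T_*\le T$. Take $T'=T_*$ and suppose that one of $p,\theta,S$ is
bounded above. By Lemma 3.7 all $T_j$ are finite. So the construction of
the indices $j_k$ can be repeated, now with the second alternative in
Lemma 3.5. Lemma 3.4, applied to the layers $j_k$, provides points at
which $|\log\rho|\le4$ and $K\ge c\,\cR_{j_k}^2\to\infty$. At these
points $p$, $\theta$ and $S$ all tend to infinity, a contradiction.

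\medskip
{\it Proof of Theorem 2.3.} We return to the unscaled variables.
Consider the data in $\mathfrak X$ for which there are $R$ and $\rho_*$
such that $C_*\rho_*R^2/M<t_*$ and (2.2)--(2.4) hold with $p_*=0$,
strictly and in the closed balls. For $m>\frac n2+1$ the $H^m$ norm
controls the $C^1$ norm, and the functional (2.1) is continuous in
$H^m$. So this set is open.

Now take any element of $\mathfrak X$ and $0\le l<\frac n2-1$. Let
$\rho_*=\rho_0(0)$. For small $R$, (2.3) and (2.4) hold strictly. Fix
$0<\eta<\frac n2-1-l$ and a nonzero $\varphi\ge0$ in $C_0^\infty(1,2)$.
Add to $u_0$ the field $-R^{-1-\eta}\varphi(r/R)\,x/r$. It vanishes in
$\overline B_R$, and its $H^l$ norm is $O(R^{n/2-1-l-\eta})\to0$. For
the new data $\cE$ stays bounded and $M$ grows like $R^{-\eta}$. The
right side of the first inequality in (2.2) is $O(\log(1/R))$. Hence the
new data belong to our set for small $R$, and the set is dense.

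\subsection{The role of the dimension}

The dimension enters through the condition $n\ge3J(\gamma)$. The
constant $J$ given by the proof is very large, and we have not computed
it. The following heuristic suggests that some restriction is inherent
in the mechanism. Guderley's shock has radius $r\sim(T-t)^{1/\varkappa}$,
so its Reynolds number with respect to the undisturbed gas is of order
$r^{2-\varkappa}$. The shock outruns viscous diffusion only if
$\varkappa>2$, whereas the values computed for $n=3$ are below $2$
\cite{Laz}.

Thus our theorems do not decide whether blow up can be stable in three
dimensions. They also say nothing about non-radial perturbations. Heat
conduction and the isentropic model are not covered either, since
Lemmas 3.3--3.5 rely on each particle keeping the entropy that viscosity
produces in it.

\begin{thebibliography}{99}

\bibitem{Bia} A. Biasi, Self-similar solutions to the compressible Euler
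equations and their instabilities, Commun. Nonlinear Sci. Numer. Simul.
103 (2021).

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth
imploding solutions for 3D compressible fluids, Forum Math. Pi 13 (2025).

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani,
Non-radial implosion for compressible Euler and Navier-Stokes in
${\mathbb T}^3$ and $\R^3$, arXiv:2310.05325.

\bibitem{CSV} J. Chen, S. Shkoller, V. Vicol, Smooth and stable Euler
implosions, arXiv:2605.00808.

\bibitem{Cia} G. Cialdea, Nonlinear stability of the Guderley imploding
shock wave in radial symmetry, arXiv:2610.01690.

\bibitem{GH} Y. Gu, X. Huang, Implosion for the three-dimensional full
compressible Navier-Stokes equations, arXiv:2612.07259.

\bibitem{Gud} G. Guderley, Starke kugelige und zylindrische
Verdichtungsst\"osse in der N\"ahe des Kugelmittelpunktes bzw. der
Zylinderachse, Luftfahrtforschung 19 (1942) 302--312.

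\bibitem{Hoff} D. Hoff, Global solutions of the Navier-Stokes equations
for multidimensional compressible flow with discontinuous initial data,
J. Differential Equations 120 (1995) 215--254.

\bibitem{JLS} J. Jang, J. Liu, M. Schrecker, On self-similar converging
shock waves, arXiv:2310.18483.

\bibitem{KS} A.V. Kazhikhov, V.V. Shelukhin, Unique global solution with
respect to time of initial-boundary value problems for one-dimensional
equations of a viscous gas, J. Appl. Math. Mech. 41 (1977) 273--282.

\bibitem{Laz} R.B. Lazarus, Self-similar solutions for converging shocks
and collapsing cavities, SIAM J. Numer. Anal. 18 (1981) 316--371.

\bibitem{Li} J. Li, Global well-posedness of non-heat conductive
compressible Navier-Stokes equations in 1D, arXiv:1908.00514.

\bibitem{LX} J. Li, Z. Xin, Entropy-bounded solutions to the compressible
Navier-Stokes equations: with far field vacuum, arXiv:1710.06571.

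\bibitem{Lie} G.M. Lieberman, Second Order Parabolic Differential
Equations, World Scientific, 1996.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the
implosion of a compressible fluid I, II, Ann. of Math. 196 (2022)
567--778, 779--889.

\bibitem{Roz} O. Rozanova, Blow up of smooth highly decreasing at
infinity solutions to the compressible Navier-Stokes equations,
J. Differential Equations 245 (2008) 1762--1774.

\bibitem{SWWZ} F. Shao, D. Wei, S. Wang, Z. Zhang, Blow-up of the 3-D
compressible Navier-Stokes equations for monatomic gases,
arXiv:2501.15701.

\bibitem{Sid} T.C. Sideris, Formation of singularities in
three-dimensional compressible fluids, Comm. Math. Phys. 101 (1985)
475--485.

\bibitem{VK} A.I. Vol'pert, S.I. Khudyaev, On the Cauchy problem for
composite systems of nonlinear differential equations, Mat. Sb. 87
(1972) 504--528.

\bibitem{Xin} Z. Xin, Blowup of smooth solutions to the compressible
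Navier-Stokes equation with compact density, Comm. Pure Appl. Math. 51
(1998) 229--240.

\bibitem{XY} Z. Xin, W. Yan, On blowup of classical solutions to the
compressible Navier-Stokes equations, Comm. Math. Phys. 321 (2013)
529--541.

\bibitem{Zab} E.I. Zababakhin, Cumulation of energy and its limits,
Sov. Phys. Usp. 8 (1965) 295--298.

\end{thebibliography}

\end{document}
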